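\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\hg}{\hat g}
\newcommand{\hw}{\hat w}

\begin{document}

\title{Global existence of radial solutions with shock formation for the full compressible Euler equations in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global radial entropy solutions of the full compressible Euler equations in the whole space $\mathbb R^3$, the origin included, for an open set of small, smooth, compactly supported radial perturbations of a constant state. The set contains a bump of pressure released from rest. Each solution forms exactly two shocks, which persist for all time. Its weighted BV norm stays bounded, and it converges to an $N$-wave of amplitude $t^{-1}(\log t)^{-1/2}$, as predicted by Landau. The main point is to control the weak singularities which the shocks emit at birth and which focus at the origin.
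\end{abstract}

\section{Introduction and Main Result}

We consider the full compressible Euler system in $\mathbb R^3$,
\begin{equation}\tag{1.1}
\left\{\begin{aligned}
&\rho_t+\operatorname{div}(\rho\mathbf u)=0,\\
&(\rho\mathbf u)_t+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla P=0,\\
&(\rho E)_t+\operatorname{div}((\rho E+P)\mathbf u)=0,
\end{aligned}\right.
\end{equation}
where $E=\frac12|\mathbf u|^2+\mathfrak e$ and $d\mathfrak e=\Theta\,dS-P\,d(1/\rho)$ with $\Theta>0$. An entropy solution is a bounded weak solution with $(\rho S)_t+\operatorname{div}(\rho S\mathbf u)\ge0$. We study radial flows near the state $(P,\mathbf u,S)=(\bar P,0,0)$ and write
\[
P=\bar P+p(t,r),\qquad \mathbf u=\frac xr\,u(t,r),\qquad U=(p,u),\qquad V=(p,u,S),\qquad r=|x|.
\]
Fix $R\ge2$. Let $\mathcal D$ be the space of $V_0=(p_0,u_0,S_0)$ for which $p_0(r)$, $\frac xru_0(r)$, $S_0(r)$ are $C^\infty$ on $\mathbb R^3$ and vanish for $r\ge R$. We give it the $C^{10}(\mathbb R^3)$ norm. The initial condition is
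\begin{equation}\tag{1.2}
t=0:\qquad V=\e V_0,\qquad V_0\in\mathcal D.
\end{equation}

We make three assumptions. The first is genuine nonlinearity, and every polytropic gas satisfies it.

\medskip
[H1]: $\rho=\rho(p,S)$ is smooth with $\rho_p>0$. Put $c=\rho_p^{-1/2}$ and choose units with $\rho(0,0)=c(0,0)=1$. Then $k:=1+c_p(0,0)>0$.
\medskip

The other two concern the radiation field of a reference datum $V_*=(p_*,u_*,S_*)\in\mathcal D$,
\[
F(y)=-\frac k2\Big(y\int_{|y|}^\infty u_*(s)\,ds+\int_{|y|}^\infty s\,p_*(s)\,ds\Big),\qquad f=F'.
\]
It is supported in $[-R,R]$. For $t>R$ the linearized solution with data $V_*$ is
\begin{equation}\tag{1.3}
p=\frac{f(r-t)}{kr},\qquad u=\frac{f(r-t)}{kr}-\frac{F(r-t)}{kr^2},\qquad S=S_*.
\end{equation}

[H2]: $F$ attains its minimum at exactly one point $y_0$, and $f'(y_0)>0$.
\medskip

Put $\Phi_\tau(y)=\frac12y^2+\tau F(y)$, and let $\mathcal O_\tau$ be the set where $\Phi_\tau$ exceeds its convex envelope.

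\medskip
[H3]: There are $\tau_1,\tau_2>0$, points $y_1<y_0<y_2$, and continuous functions $y_i^\pm$ on $[\tau_i,\infty)$, with $y_i^\pm(\tau_i)=y_i$ and $y_i^-<y_i<y_i^+$ for $\tau>\tau_i$, such that
\[
\mathcal O_\tau=\bigcup_{i:\,\tau_i<\tau}\big(y_i^-(\tau),y_i^+(\tau)\big).
\]
For $y\notin\mathcal O_\tau$ we have $1+\tau f'(y)>0$, except at the two points $(\tau_i,y_i)$. There $1+\tau_if'(y_i)=f''(y_i)=0$ and $f'''(y_i)>0$.
\medskip

By the Hopf--Lax formula, [H3] says that the solution of Burgers' equation with data $f$ has two shocks, which are born in a nondegenerate way and never collide. The following criterion is proved in section 2.

\begin{lem}
Assume {\upshape[H2]}. Suppose that $\{f'<0\}$ consists of two intervals, one on each side of $y_0$, and that in each of them $f''$ has exactly one zero, which is simple. Then {\upshape[H3]} holds. In particular {\upshape[H2]} and {\upshape[H3]} hold for $u_*=0$, $p_*=e^{-1/(1-r^2)}\mathbf 1_{r<1}$ and any $S_*$.
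\end{lem}

Our main result is the following.

\begin{thm}
Assume {\upshape[H1--H3]}. There are $\eta,C>0$ such that, if $0<\e<\eta$ and $\|V_0-V_*\|_{C^{10}}<\eta$, the Cauchy problem {\upshape(1.1) (1.2)} has a radial entropy solution on $[0,\infty)\times\mathbb R^3$ with the following properties.

{\upshape(i)} There are times $T_1,T_2$, with $\e\log T_i\to\tau_i$ as $\eta\to0$, and two disjoint curves $r=\phi_i(t)$, $t\ge T_i$. The solution is $C^\infty$ for $t<\min T_i$. It is continuous off these curves, also at $r=0$, and $C^1$ off the curves for $r>0$. For $t>T_i$ the curve $\phi_i$ is a $C^1$ Lax shock, whose strength vanishes like $(t-T_i)^{1/2}$ as $t\downarrow T_i$.

{\upshape(ii)} For all $t\ge0$,
\[
\operatorname{TV}_{\mathbb R_+}\big(rV(t,\cdot)\big)\le C\e,\qquad
\|U(t,\cdot)\|_{L^\infty}\le\frac{C\e}{(1+t)\sqrt{1+\e\log(1+t)}}.
\]

{\upshape(iii)} There are $\ell_1,\ell_2\in[C^{-1}\sqrt\e,C\sqrt\e]$ such that, as $t\to\infty$,
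\begin{gather*}
\phi_i(t)=t+(-1)^i\ell_i\sqrt{\log t}+O\big((\log t)^{1/4}\big),\\
\sup_{r\ge0}\Big|U(t,r)-\frac{r-t}{k\,t\log t}\,\mathbf 1_{\phi_1(t)<r<\phi_2(t)}\,(1,1)\Big|=O\big(t^{-1}(\log t)^{-3/4}\big).
\end{gather*}
The constants in these two error terms may depend on $\e$.
\end{thm}

Three difficulties have to be overcome. First, a shock emits at its birth an incoming wave and an entropy wave which are no better than $C^{1,1/2}$ (see \cite{BDSV}). The incoming wave loses a derivative when it focuses, so no Lipschitz bound is available at the origin. We use two quantities $A,B$ which are transported up to quadratic errors, and we estimate their derivatives in $L^{3/2}(dr)$. This makes the gradient integrable along characteristics through the origin.

Second, the reflected wave travels outward and steepens. It must be absorbed by the rear shock before it can break. A cancellation, which holds both in smooth regions and across shocks, gives its profile a slope $O((t-r)^{-5/2})$, and this is enough.

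Third, the rear shock may be born after its characteristics have crossed both singular waves of the front shock. To show that only one shock is born we need three derivatives of the characteristic map, more than these waves possess. A null structure removes their self-interaction, and a bilinear estimate controls their product.

\begin{rem}
We do not prove uniqueness after the first shock has formed, and we do not treat all small data. Assumption {\upshape[H3]} excludes collisions of shocks. A collision sends a shock or a centered wave toward the origin, and we expect, without claiming it, that the solution then ceases to be small.
\end{rem}

This work is motivated by Yin and Zhou \cite{YZ}. They obtained global radial solutions with bounded weighted BV norm for semilinear systems under a null condition. They proposed this as a first step toward singularity formation and global weak solutions for radial conservation laws in 3D. In one dimension global weak solutions are given by Glimm's theorem \cite{Gl}, but BV estimates fail in general in higher dimensions \cite{Ra}. Theorem 1.1 carries out both parts of that program for gas dynamics on an open set of data, with the same weight $r$.

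Let us describe the closest earlier results. For the breakdown of small smooth flows see Sideris \cite{Si}, Godin \cite{Go}, Christodoulou \cite{Ch}, and Klainerman, Wang, Yang and Yu \cite{KWYY}. Following Lebaud \cite{Le}, H.~Yin \cite{Yi} constructed the shock which issues from the first singularity of a radial solution of (1.1); see also \cite{CL,BDSV}. These constructions are local in time. Abbrescia, Speck and Yu \cite{ASY} obtained the whole maximal classical development, or a global smooth solution, for radial isentropic data with a $1/r$ tail. The behavior (iii) was predicted by Landau \cite{La}. Ginsberg and Rodnianski \cite{GR} proved it without symmetry for the irrotational model, for data which already contain two shocks and are close to an $N$-wave. They do not treat the formation of either shock. For the isentropic system, compensated compactness gives global radial weak solutions with large data \cite{CP,CW}, but neither their boundedness nor their structure. For the full system there are special self-similar flows which continue past an implosion \cite{CCSV}. We know of no earlier result which follows a smooth compactly supported perturbation of a constant state for (1.1), as a piecewise classical solution, through shock formation and for all time.

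Several tools are borrowed. We use the wave decomposition of John \cite{Jo}, and characteristic coordinates as in Alinhac \cite{Al} and Christodoulou \cite{Ch}. Characteristic methods for rough radial waves at the origin appear in Zhou and Lei \cite{ZL}.

The paper is organized as follows. Section 2 derives the equations and the jump relations. Section 3 defines approximate solutions and states the a priori assumptions. Section 4 contains the first order estimates, and section 5 the bilinear estimate. Section 6 treats the birth and motion of the shocks. Section 7 gives the second order estimate up to the origin. Theorem 1.1 is proved in section 8.

\section{Radial system and jump relations}

We begin with the Burgers profile.

\medskip
{\bf Proof of Lemma 1.1.} Let $y_i$ be the two zeros of $f''$ and put $\tau_i=-1/f'(y_i)$. The set $\{\Phi_\tau''<0\}$ consists of one interval $I_i(\tau)\ni y_i$ for each $i$ with $\tau_i<\tau$. The closure of $I_i(\tau)$ lies in $\mathcal O_\tau$, every component of $\mathcal O_\tau$ contains some $I_i(\tau)$, and $y_0\notin\mathcal O_\tau$. This gives the form of $\mathcal O_\tau$ and the sign of $1+\tau f'$. A limit of doubly supporting lines is a supporting line, so the end points are continuous and tend to $y_i$ as $\tau\downarrow\tau_i$.

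In the example $f=\frac k2yp_*(|y|)$ and $y_0=0$. Here $f'<0$ exactly when $2-\sqrt3<y^2<1$. On $|y|<1$, $f''$ is a negative multiple of $y(3-4y^2-y^4)$, which has a simple zero at $y^2=\sqrt7-2$. \hfill$\Box$

\begin{lem}
We have $y_1^+<y_0<y_2^-$. As $\tau\to\infty$, $y_1^+,y_2^-\to y_0$, $y_1^-\to-\infty$ and $y_2^+\to\infty$. For $\tau>\tau_i$ the pair $y_i^\pm$ solves
\begin{equation}\tag{2.1}
\frac{dy^\pm}{d\tau}=\pm\frac{f(y^-)-f(y^+)}{2(1+\tau f'(y^\pm))}.
\end{equation}
It is the only solution with $y^-<y^+$ and positive denominators which tends to $(y_i,y_i)$ as $\tau\downarrow\tau_i$.
\end{lem}

\begin{proof}
The tangent to $\Phi_\tau$ at $y_0$ supports the graph and touches it nowhere else, which gives the inequalities. If $y(\tau)\notin\mathcal O_\tau$ converges to $y$ along a sequence $\tau\to\infty$, then the tangent to $F$ at $y$ supports $F$. Hence $y=y_0$, and the limits follow. Differentiating the equations of a double tangent gives (2.1).

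Conversely, along a solution of (2.1) both $\Phi_\tau'(y^\pm)$ have derivative $\frac12(f(y^-)+f(y^+))$, so they are equal. Then $\Delta=\Phi_\tau(y^+)-\Phi_\tau(y^-)-\Phi'_\tau(y^\pm)(y^+-y^-)$ satisfies $d\Delta/d\tau=\Delta/\tau$, so $\Delta=0$. Thus $y^\pm$ span a double tangent. Near $y_i$ there is only one, because $\Phi_\tau''$ is strictly convex there.
\end{proof}

We fix $\bar\tau>1+\max\tau_i$ so that $f'>0$ on $[y_1^+(\bar\tau),y_2^-(\bar\tau)]$, $y_1^-(\bar\tau)<-R-1$ and $y_2^+(\bar\tau)>R+1$. We then fix $R_1$ with $|y_i^\pm|<R_1-1$ for $\tau\le\bar\tau$.

Now let $\lambda=u+c$ and
\[
L=\partial_t+\lambda\partial_r,\qquad M=\partial_t+(u-c)\partial_r,\qquad D=\partial_t+u\partial_r.
\]
Their integral curves are the outgoing characteristics, the incoming characteristics and the particle paths. Put
\begin{gather*}
n=Mp,\qquad g=(g_1,g_2)=(Lp,LS),\qquad e=u/r,\\
w=|n|+|g_1|+|e|,\qquad \hw=w+|g_2|,\qquad \hg=|g_1|+|g_2|+|e|.
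\end{gather*}
A smooth radial solution satisfies
\begin{equation}\tag{2.2}
Dp+\rho c^2(u_r+2e)=0,\qquad Du+p_r/\rho=0,\qquad DS=0.
\end{equation}
Therefore
\begin{equation}\tag{2.3}
\begin{gathered}
p_r=\frac{g_1-n}{2c},\qquad u_r=-\frac{g_1+n}{2\rho c^2}-2e,\qquad S_r=\frac{g_2}c,\\
Lu=-\frac{g_1}{\rho c}-2ce,\qquad Mu=\frac n{\rho c}+2ce.
\end{gathered}
\end{equation}
In particular $|\partial V|\lesssim\hw$ and $|LV|\lesssim\hg$; throughout, $V$ is small. The symbol $\N$ denotes any quadratic form in $(n,g_1,g_2,e)$, with coefficients smooth in $V$, which contains neither $n^2$ nor $g_2^2$.

\begin{lem}
We have
\begin{equation}\tag{2.4}
Mg_1=\frac{c(g_1-n)}r+\N,\qquad Ln+\lambda_rn=\frac{c(g_1-n)}r+\N,\qquad Dg_2=\N.
\end{equation}
\end{lem}

\begin{proof}
From (2.2),
\[
MLp=\frac{2c^2p_r}r+Dp\,D\log(\rho c^2)-\frac{c^2p_r\rho_r}\rho+\rho c^2(u_r^2+2e^2)+(Mc-cu_r)p_r.
\]
The coefficients of $n^2$ in the last four terms are
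\[
\frac1{4\rho c^2}+\frac{c_p}{2c},\qquad-\frac1{4\rho c^2},\qquad\frac1{4\rho c^2},\qquad-\frac1{4\rho c^2}-\frac{c_p}{2c}.
\]
Their sum is zero, and $g_2$ occurs only multiplied by $p_r$. The second equation follows from $[M,L]=2(Lc-c\lambda_r)\partial_r$. Finally, $Dg_2=g_2(Dc/c-u_r)$.
\end{proof}

At the origin we use
\[
h=\int_0^pc(p',S)\,dp',\qquad A=rg_1+h,\qquad B=rn-h.
\]
Since $u=re$, (2.4) gives
\begin{equation}\tag{2.5}
MA=r\N-h_Sg_2,\qquad LB=-r\lambda_rn+r\N-h_Sg_2.
\end{equation}
As $h_S=O(|p|)$, it follows that
\begin{equation}\tag{2.6}
|MA|+|LB|\lesssim(rw+|p|)\hw .
\end{equation}
We have $A+B=0$ at $r=0$, and $U$ is recovered from
\begin{equation}\tag{2.7}
(rh)_r=\tfrac12(A-B)+rh_SS_r,\qquad (r^2u)_r=-\frac{r(A+B)}{2\rho c^2}.
\end{equation}
The operator $\partial_m=(\rho r^2)^{-1}\partial_r$ commutes with $D$. Hence $S$, $\partial_mS$ and $\partial_m^2S$ are constant along particle paths. Our second order quantities are
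\[
Y_1=LA,\qquad Y_2=MB,\qquad Y_0=r(\rho r^2)^2\partial_m^2S,\qquad |Y|=\max(|Y_1|,|Y_2|).
\]
From $g_2=c\rho r^2\partial_mS$ we get
\begin{equation}\tag{2.8}
Lg_2=\frac{c^2Y_0}r+O\big(|g_2|(\hg+r^{-1})\big),\qquad|\partial g_2|\lesssim\frac{|Y_0|}r+|g_2|(\hw+r^{-1}).
\end{equation}

Far from the origin we use $\pi=\int_0^p(\rho c)^{-1}(p',S)\,dp'$ and $z=u-\pi$. By (2.3),
\begin{equation}\tag{2.9}
Mz=2ce+\pi_Sg_2,\qquad Lz=G-\pi_Sg_2,\qquad G:=-\frac{2g_1}{\rho c}-2ce.
\end{equation}
The cancellation mentioned in the introduction concerns
\[
a=rG+2z+\tfrac k2u^2 .
\]

\begin{lem}
If $r|g_2|\lesssim1$, then
\begin{equation}\tag{2.10}
|Ma|\lesssim|rG|\hw+|V|(\hg+|u||n|)+r|g_2|w,\qquad A=-\tfrac12\rho c\,a+O(|V||U|).
\end{equation}
\end{lem}

\begin{proof}
By (2.9),
\[
MG=L(2ce)+2D(\pi_Sg_2)+\big(M\lambda-L(u-c)\big)\frac{G-2ce-2\pi_Sg_2}{2c}.
\]
Since $Lu=G/2-ce$, we have $rL(2ce)=cG-4c^2e+O(|u|\hg)$. Also $D(\pi_Sg_2)=O(|g_2|w)$. Hence $M(rG+2z)=-uM\lambda$ up to the stated errors. By (2.3), $M\lambda=kMu+O(|V||n|+\hg)$, so this term is cancelled by $M(\frac k2u^2)$. For the formula for $A$, insert $rg_1=-\rho c(rG/2+cu)$. The function $\rho cz-\rho c^2u+h$ has no linear part and vanishes for $U=0$.
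\end{proof}

On a curve $r=\phi(t)$ with speed $\sigma$, the signs $-$ and $+$ denote the traces from $r<\phi$ and $r>\phi$. We put $[X]=X^--X^+$ and $j=[p]$, and a dot denotes $d/dt$ along the curve. The functions $z,S$ are constant in plane outgoing simple waves. By the classical theory of weak shocks \cite{CF,Lax}, the Rankine--Hugoniot conditions for a weak outgoing shock are therefore
\begin{equation}\tag{2.11}
([z],[S])=j^3\Psi(V^+,j)+\omega(t),\qquad\sigma=\tfrac12(\lambda^-+\lambda^+)+j^2\Psi_0(V^+,j),
\end{equation}
with smooth $\Psi,\Psi_0$ and $\omega=0$. For $j>0$ such a shock satisfies the Lax inequalities and the entropy inequality. Our approximate solutions will have a small nonzero $\omega$.

\begin{lem}
Assume {\upshape(2.11)}, $j>0$, $|\omega|\le j^2$ and $r\hg^\pm\lesssim1$. Let $\theta=(\lambda-\sigma)/(2c)$ on each side. Then, with error terms summed over both sides,
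\begin{gather}
\sigma-\lambda^\pm=\pm\tfrac k2j\,(1+O(|V|)),\qquad[u]=j\,(1+O(|V|)),\tag{2.12}\\
\dot z=(1-\theta)G+2\theta ce-(1-2\theta)\pi_Sg_2,\qquad\dot S=(1-2\theta)g_2,\tag{2.13}\\
|[\dot z]|+|[\dot S]|\lesssim j^2(\hg+j|n|)+|\dot\omega|,\tag{2.14}\\
|(Lg)^-|\lesssim|(Lg)^+|+j^4|n_r|+j^3n^2+\frac{j|n|+\hg}r+|\ddot\omega|.\tag{2.15}
\end{gather}
\end{lem}

\begin{proof}
We have $\lambda=z+\pi+c$ and $[z],[S]=O(j^2)$, which gives (2.12). The derivative along the curve is $(1-\theta)L+\theta M$ with $\theta=O(j)$. This gives (2.13), the bound $|\dot V|+|\dot\theta|\lesssim\hg+j|n|$, and (2.14). By (2.4),
\[
\dot g_i=(1+O(j))Lg_i+O(j\hw/r),\qquad|\dot e|\lesssim\frac{\hg+j|n|}r,\qquad|\dot n|\lesssim j|n_r|+n^2+\frac{\hw}r.
\]
Moreover $|\ddot V|\lesssim|\dot g|+|\dot e|+(\hg+j|n|)\hw+j|\dot n|$, and the second derivative of $j^3\Psi$ is $O(j^2|\ddot V|+j|\dot V|^2)$. In (2.13) the matrix multiplying $g$ is uniformly invertible. Differentiating (2.11) twice and absorbing $j^2|(Lg)^-|$ gives (2.15).
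\end{proof}

\section{Approximate solutions}

From now on, constants depend only on the gas, $R$ and $V_*$, unless we say otherwise. The symbol $o(1)$ denotes a quantity which tends to zero with $\eta$, uniformly in everything else. Put
\[
t_0=\log(1/\e),\qquad\tau=\e\log(t/t_0),\qquad s=t-r.
\]
By the usual energy estimates, the solution is smooth on $[0,t_0]$ and differs from the linearized solution with data $\e V_0$ by $O(\e^2t_0)$ in $C^5$.

For $t\ge t_0$ we label each outgoing characteristic by the value $\xi$ of $r-t$ at which it leaves $\{t=t_0\}\cup\{r=0\}$. A label disappears when its characteristic enters a shock. We call $\{|\xi|\le R_1\}$ the \emph{pulse} and $\{\xi\le-R\}$ the \emph{tail}; the two overlap. We have $V=0$ for $\xi\ge R$. In the pulse we use the coordinates $(t,\xi)$, in which $L=\partial_t$, and a prime denotes $\partial_\xi$. Define
\[
\mu=r',\qquad v=\frac{krp}\e,\qquad q=-\frac{k\mu rn}{2\e}.
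\]
By (1.3), at $t=t_0$,
\begin{equation}\tag{3.1}
\begin{gathered}
\mu=1,\quad(v,q)=(f,f')+o(1)\ \text{in }C^2,\qquad|A|+|B|\lesssim\e^2t_0^2\ \text{in the tail},\\
|z|\lesssim\e t_0^{-2},\quad|a|\lesssim\e^2t_0^2\quad\text{for }r\ge t_0/2.
\end{gathered}
\end{equation}

We use two classical local results, which we combine by finite speed of propagation. First, a smooth solution of (1.1) near the constant state continues as long as its gradient is bounded \cite{Ma}. Second, in $r>0$ the free boundary problem (2.2), (2.11), with $\lambda^+<\sigma<\lambda^-$ and smooth data compatible to all orders, has a local piecewise smooth solution. It continues as long as the piecewise $C^1$ norm is bounded and these inequalities hold uniformly \cite{LY}. The solvability condition of \cite{LY} holds because (2.11) prescribes $(z,S)^-$, the two modes which leave the shock.

These results do not apply at the birth of a shock, so we start each shock with a tiny positive strength. Fix $0<\vartheta\le\exp(-\e^{-2})$. We call $(T_*,\xi^*)$, with position $r_*$, a \emph{birth point} if the following holds nearby as $t\uparrow T_*$. The solution converges smoothly away from $\xi^*$; the limits of $V,g$ are continuous in $\xi$; the limits of $\mu,q$ are $C^1$; and
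\[
q<0,\qquad\mu(T_*,\xi)\approx(\xi-\xi^*)^2.
\]
At a birth point, take a cutoff $\chi$ which equals $1$ near $r_*$ and has very small support. Replace $V(T_*,r)$ by
\[
V\big(T_*,\ r+\delta^3\chi(r)\operatorname{sgn}(r-r_*)\big).
\]
Labels and characteristics are carried along by the same map.

In this paragraph and the next, constants may depend on the solution before $T_*$, and $\delta\to0$. The labels at the new jump satisfy $|\xi^\pm-\xi^*|\approx\delta$, and $|n|=O(\delta^{-2})$ on the labels that remain. Where $\chi=1$ the operation is a translation. It leaves $\mu$ unchanged and affects the other quantities only through the explicit variable $r$. Thus $v,q,q',g$ change by $O(\delta^3)$, and by (2.4) $Lg$ changes by $O(\delta^3(1+|n|))=O(\delta)$. Where $\chi\ne1$ everything is smooth and changes by $O(\delta^3)$.

The new data determine the Taylor series at $T_*$ which $\omega$ must have for (2.11) to be compatible to all orders. Since $z_r,S_r$ are bounded and $j=O(\delta)$, we find $\omega(T_*)=O(\delta^3)$. By (2.13), the continuity of $g$ and $j^3|n|=O(\delta)$, we find $\dot\omega(T_*)\to0$. We cut off the affine part of the series on a unit interval. We realize the rest by Borel's lemma on an arbitrarily short interval, with second derivative bounded independently of its length. For small $\delta\le\vartheta$ this gives a smooth $\omega$ on $[T_*,\infty)$, vanishing for $t\ge T_*+1$, with
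\begin{equation}\tag{3.2}
|\omega|\le\vartheta(\delta^2+t-T_*),\qquad|\dot\omega|\le\vartheta,\qquad|\ddot\omega|\le\vartheta(t-T_*)^{-1/2}.
\end{equation}
We also take $\delta$ so small that the changes listed above are less than $\vartheta$. We then continue the solution with a shock satisfying (2.11).

The resulting piecewise smooth function is called an \emph{approximate solution}. There will be two births, both with $\tau\le\bar\tau$, where $\vartheta\le(\e/t)^{10}$. The changes made at a birth are therefore absorbed by the error terms below, and we do not display them.

Fix a small $d>0$, depending only on $F$, with $d<\frac12|y_i-y_0|$ and $|y_i|+d<R$. Let
\[
\mathcal B_i=\{|\tau-\tau_i|\le d^3,\ |\xi-y_i|\le d\}.
\]
Consider an approximate solution on $[0,T)$, $T<\infty$, which satisfies the following for $t\ge t_0$.

\begin{itemize}
\item[(A0)] There is at most one birth in each $\mathcal B_i$ and no other. We denote it by $(T_i,\xi_i^*)$, its parameter by $\delta_i$, its shock by $\phi_i$, and the labels on the two sides by $\xi_i^\pm$. The shocks do not meet, and both are present when $\tau\ge\bar\tau$. For $\tau\le\bar\tau$, $\xi_1^\pm\in(-R_1,y_0)$ and $\xi_2^\pm\in(y_0,R_1)$.
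\item[(A1)] $|V|\le\e^{1/2}$ and $|S|+|S_r|\le\e^{1/2}(1+r)^{-2}$.
\item[(A2)] In the tail, $s\ge1$, $\tau\le\e^{-1/4}s^2$ and $|A|+|B|\le\e^{3/2}s^{-5/2}$.
\item[(A3)] In the pulse, $|v|+|q|\le K$, $\mu\le K(1+\tau)$, $|z|\le\e/t$ and $|g_1|\le\e t^{-7/4}$. Here $K=2+\sup|f|+\sup|f'|$.
\item[(A4)] On $\phi_i$, $j>0$ and $j^2|n^\pm|\le\e^2t^{-3}$. For $\tau\le\bar\tau$, also
\[
j^5|n_r^\pm|\le t^{-6},\qquad j^2\ge\e^4t^{-3}\big(\delta_i^2+\min(1,t-T_i)\big).
\]
\item[(A5)] $\|Y(t,\cdot)\|_{L^{3/2}(0,1)}\le\exp(t^2)$.
\end{itemize}

These hold for $T$ close to $t_0$. In sections 4--7 we assume them and improve each of them, with constants independent of $T$ and $\vartheta$.

\section{First Order Estimate}

At each time the tail is an interval which starts at $r=0$ and contains no shock. By (2.7), (A1), (A2) and Gronwall's inequality, $r|U|\lesssim\int_0^r(|A|+|B|)$. Hence
\begin{equation}\tag{4.1}
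|U|\lesssim\e^{3/2}t^{-1}s^{-3/2},\qquad rw\lesssim\e^{3/2}s^{-5/2}\qquad\text{in the tail}.
\end{equation}
In the pulse, (A1) and (A3) give $|r-t|\lesssim1+\tau$ and $|U|\lesssim\e/t$. Each shock borders the pulse, so $j\lesssim\e/t$. By (3.2) and (A4), Lemma 2.4 applies.

\begin{lem}
We have $|S|\lesssim\e(1+r)^{-3}$ and $|g_2|\lesssim\e\min(r,r^{-3})$. Moreover $|Y_0|\lesssim\e r$ for $r\le2R$, and $S=0$ for $2R\le r\le3R$.
\end{lem}

\begin{proof}
The radius of a particle changes only by a factor $1+o(1)$. Indeed, it crosses the pulse in time $O(1+\tau)$, while for $t\le t_0$ and in the tail the mass it encloses is constant and $\rho=1+o(1)$. Particles starting in $r\le4R$ meet no shock. For them the claims follow from the transport of $S,\partial_mS,\partial_m^2S$. The other particles start with $S=0$ and cross at most two shocks, at times $t\approx r$. At each crossing (2.11), (2.13), (2.14) and (A4) give $|[S]|\lesssim\e^3t^{-3}$ and $|g_2^-|\lesssim|g_2^+|+\e^3t^{-3}$.
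\end{proof}

This improves (A1). The next lemma replaces the Lipschitz bound at the origin. Let $\mathcal AX(r)=r^{-1}\int_0^rX$.

\begin{lem}
For $r\le1$,
\begin{equation}\tag{4.2}
w\lesssim\mathcal A|Y|+\e\mathcal Aw+1.
\end{equation}
On each time interval of length $3$ there is a nonincreasing function $\varpi(r)$ on $(0,1]$ with
\begin{equation}\tag{4.3}
w\le\varpi,\qquad\int_0^1\varpi\,dr\lesssim\e,\qquad\int_0^1(1+\varpi)w^{3/2}dr\lesssim1+\int_0^1(1+\varpi)|Y|^{3/2}dr.
\end{equation}
\end{lem}

\begin{proof}
Put $Q=|A_r|+|B_r|$. By (2.6) and (4.1), $Q\lesssim|Y|+\e(w+1)$. Since $A+B=r(g_1+n)$ vanishes at $r=0$, we have $|g_1+n|\le\mathcal AQ$, and (2.7) gives $|e|\lesssim\mathcal AQ$. Also by (2.7),
\[
rcp_r=\tfrac12(A-B)-h=\tfrac12\big((A-B)-\mathcal A(A-B)\big)+O(r).
\]
So $|p_r|\lesssim\mathcal AQ+1$, and (4.2) follows.

At each time $w$ is bounded, so the term $\e\mathcal Aw$ can be absorbed. H\"older's inequality gives $\sup r^{2/3}w\lesssim1+\|Y\|_{L^{3/2}(0,1)}$. By (4.1) and (A5), on $[t_1,t_1+3]$ we may take
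\[
\varpi=C\min\big(\e^{3/2}t_1^{-5/2}r^{-1},\ \exp((t_1+3)^2)\,r^{-2/3}\big).
\]
Its integral is $O(\e^{3/2}t_1^{-5/2}(t_1^2+\log\frac1\e))=O(\e)$. The last claim follows from (4.2) and Hardy's inequality. That inequality holds on every interval $(0,r)$, hence with every nonincreasing weight.
\end{proof}

\begin{lem}
For $r\ge t/2$,
\begin{equation}\tag{4.4}
|z|\lesssim\e(1+\tau)t^{-2},\qquad|a|\lesssim\e^{7/4}t^{-5/2},\qquad|A|\lesssim\e^{7/4}t^{-5/2}+\e t^{-1}|U|.
\end{equation}
\end{lem}

\begin{proof}
Follow the incoming characteristic backward to the constant state or to $t=t_0$. Along it time and radius are comparable to $t$, and $|V|\lesssim\e/t$. It crosses at most two shocks. In the pulse $|dt|=\mu|d\xi|/(2c)$, so $|n\,dt|\lesssim\e t^{-1}|d\xi|$. Together with (A3), (4.1) and Lemma 4.1 this gives
\begin{equation}\tag{4.5}
\int\hw\,dt\lesssim\frac\e t,\qquad\int|U|\,dt\lesssim\frac{\e(1+\tau)}t,\qquad\int|g_2|\,dt\lesssim\frac\e{t^2}.
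\end{equation}
The bound for $z$ follows from (2.9), (2.11) and (3.1).

In (2.10) use $|rG|\lesssim|a|+|z|+u^2$ and $\hg\lesssim(|a|+|U|)/r+|g_2|$. By (4.5),
\[
\int|Ma|\,dt\lesssim\e t^{-1}\sup|a|+\e^2(1+\tau)t^{-3}.
\]
At a shock, multiply (2.13) and (2.14) by $r$. Using (A4), we get
\[
\big|[rG]+2[\theta cu]\big|\lesssim j(|a^-|+|a^+|)+\e^2(1+\tau)t^{-3}.
\]
By (2.12),
\[
2[\theta cu]=\tfrac k2j(u^-+u^+)+O(\e^3t^{-3})=\tfrac k2[u^2]+O(\e^3t^{-3}).
\]
Since $[z]=O(\e^3t^{-3})$, the jump $[a]$ obeys the same bound as $[rG]+2[\theta cu]$. With (3.1) we conclude that $|a|\lesssim\e^2t_0^5(1+\tau)t^{-3}\lesssim\e^{7/4}t^{-5/2}$. The bound for $A$ follows from (2.10).
\end{proof}

\begin{lem}
In the tail, $s=(1+o(1))|\xi|$ and $|A|+|B|\lesssim\e^{7/4}s^{-5/2}$.
\end{lem}

\begin{proof}
For $r\ge t/2$ the bound for $A$ follows from (4.4) and (4.1). By (2.6) and (4.1),
\[
|MA|+|LB|\lesssim\e^{3/2}s^{-5/2}\hw .
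\]
Along an incoming characteristic in $r\le t/2$, the time varies by a bounded factor and $s\approx t$. By (4.3), (4.1) and Lemma 4.1, $\int\hw\,dt\lesssim\e$ there. This proves the bound for $A$ everywhere.

Now follow an outgoing characteristic backward from a point $(t,r)$. We have $|Ls|\lesssim|U|+|S|$. As long as $s$ stays within a factor $2$ of its final value, (A2) shows that it changes by at most $C(\e^{1/2}\tau s^{-3/2}+\e)\lesssim\e^{1/4}s^{1/2}$. This proves the first claim. On the same curve,
\[
\int\hw\,dt\lesssim\e+\e^{3/2}s^{-5/2}\log t\lesssim\e^{1/4},
\]
again by (A2). The curve starts at $t=t_0$, or at $r=0$ where $B=-A$. The bound for $B$ follows.
\end{proof}

In the pulse, (4.4) and (2.9) give $\hg\lesssim\e t^{-2}$ and $|A|\lesssim\e t^{-2}$. We have
\[
L\mu=\mu\lambda_r,\qquad L(rp)=A+O(|U|^2),\qquad L(\mu rn)=\mu(cg_1+r\N),
\]
the last by (2.4). With (2.3) it follows that
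\begin{equation}\tag{4.6}
\begin{gathered}
L\mu=\frac\e r\,q\,(1+O(\e/t))+O(\e\mu t^{-2}),\qquad v'=\frac qc+O(\mu/t),\\
|Lv|+|Lq|\lesssim(1+\tau)t^{-2}.
\end{gathered}
\end{equation}
Integrating from $t_0$, we obtain
\begin{equation}\tag{4.7}
v=f(\xi)+o(1),\qquad q=f'(\xi)+o(1),\qquad\mu=1+\tau f'(\xi)+o(1)(1+\tau).
\end{equation}
Thus (A3) is improved. For $\tau\ge\frac12\min\tau_i$ the time is exponentially large in $1/\e$, and (4.6) gives, at fixed $\xi$,
\begin{equation}\tag{4.8}
|\partial_\tau v|+|\partial_\tau q|+|\partial_\tau\mu-q|\lesssim t^{-1/2}.
\end{equation}

\section{Bilinear Estimate in the pulse}

In this section we work in the pulse with $\tau\le\bar\tau$. Put
\[
x=1/r,\qquad\nu=rV/\e,\qquad\gamma=r^2g/\e,\qquad X=(\mu,q)^T.
\]
These quantities are bounded. The letter $H$ denotes any smooth function of $(\e,x,\nu,X,\gamma)$. By (2.3) and (2.4), $Lx$ and $x'$ have the form $x^2H$, while $L\nu$ and $\nu'$ have the form $H$. Since $M=L-2c\mu^{-1}\partial_\xi$ and $D=L-c\mu^{-1}\partial_\xi$, we also have
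\begin{gather}
LX=\e x\,\mathsf EX+x^2H,\qquad\mathsf E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\tag{5.1}\\
\gamma_i'=\mu b_iL\gamma_i+H,\qquad b_1=\frac1{2c},\quad b_2=\frac1c.\tag{5.2}
\end{gather}
No negative power of $\mu$ appears, because $\N$ does not contain $n^2$. Let $\Gamma_i=|L\gamma_i|$ and $\Gamma=\Gamma_1+\Gamma_2$. For a function of one variable, $\|\cdot\|_*$ is the supremum of its $L^{3/2}$ norms over unit intervals.

\begin{lem}
We have $\|\Gamma\|_*\lesssim1$ on each outgoing characteristic, as a function of $t$, and on each time slice, as a function of $r$. Moreover $|X'|\lesssim1$.
\end{lem}

\begin{proof}
Applying $L$ to (5.2) gives
\begin{equation}\tag{5.3}
|(\partial_\xi-\mu b_1L)L\gamma_1|\lesssim1+\Gamma_1+\Gamma_2.
\end{equation}
The operator on the left is $d/d\xi$ along incoming characteristics. By (2.8) and the transport of $\partial_m^2S$, the quantity $1+\Gamma_2$ varies by a bounded factor along a particle path between shocks.

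On $\phi_i$, (A4) bounds $j^4|n_r|+j^3n^2+j|n|/r$ by
\[
Ct^{-4}/j\lesssim\e^{-2}t^{-5/2}\big(1+(t-T_i)^{-1/2}\big).
\]
Since $t$ is exponentially large there, (2.15) and (3.2) give
\begin{equation}\tag{5.4}
\Gamma^-\lesssim\Gamma^++1+(t-T_i)^{-1/2}.
\end{equation}

Label incoming characteristics and particle paths by their radii $\alpha_1,\alpha_2$ at time $t_0$. Across the pulse $\int\hw\,dt\lesssim\e/t$ on both families, as in (4.5). At a shock $\partial_r\alpha_i$ changes by a factor $1+O(j)$. Hence $\partial_r\alpha_i=1+o(1)$. So $\alpha_1,\alpha_2,t$ are equivalent Lipschitz parameters on outgoing characteristics and on shocks, and $\alpha_1,\alpha_2,r$ are equivalent on time slices.

Divide the pulse into three zones at the labels $\xi_1^*,\xi_2^*$, using $y_i$ if the $i$-th birth has not occurred. Both families cross the zones from right to left. In one zone, let $\bar\Gamma_i(\alpha_i)$ be the supremum of $\Gamma_i$ on the curve $\alpha_i$, and let $\Gamma_i^{\rm in}$ be its value on entry. Then
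\[
\bar\Gamma_2\lesssim1+\Gamma_2^{\rm in},\qquad\bar\Gamma_1\lesssim1+\Gamma_1^{\rm in}+\int\Gamma_2\,d\xi.
\]
By Minkowski's inequality the last integral has norm $\lesssim\|\bar\Gamma_2\|_*$. The entry values are bounded at $t=t_0$ and vanish at $\xi=R_1$. Otherwise they are controlled by the preceding zone, through continuity or (5.4). Since $(t-T_i)^{-1/2}\in L^{3/2}_{\rm loc}$, three steps prove the bound for $\Gamma$.

Finally, (5.1) and (5.2) give
\begin{equation}\tag{5.5}
LX'=\e x\,\mathsf EX'+x^2O(1+|X'|+\mu\Gamma).
\end{equation}
We have $\int\e x\,dt=\tau+o(1)$ and $\int x^2(1+\Gamma)dt=o(1)$. So $X'$ is bounded.
\end{proof}

A second derivative of $X$ produces terms quadratic in $\Gamma$, which Lemma 5.1 does not control. We shall see that only the product $\Gamma_1\Gamma_2$ survives. Let $\mathcal P_i$ be the part of the strip $\{|\xi-y_i|\le d,\ \tau\le\bar\tau\}$ before the $i$-th birth.

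\begin{lem}
In $\mathcal P_i$ we have $\mu\Gamma_1\Gamma_2\lesssim\Gamma_2$.
\end{lem}

\begin{proof}
Consider a point of $\mathcal P_i$ where $\Gamma_2\ne0$, and let $\mu_0$ be the value of $\mu$ there. Its particle has crossed a shock. By (A0), this forces $i=1$, and the shock is $\phi_2$. For any particle let $\zeta$ be its radius at time $T_2$ minus $\phi_2(T_2)$. On $\phi_2$ we have $\zeta\approx t-T_2$. Ahead of $\phi_2$, $\Gamma_2=0$ and $\Gamma_1\lesssim1$. So (5.4) gives $\Gamma_2\lesssim1+\zeta^{-1/2}$ behind it where $\zeta>0$.

Follow the incoming characteristic backward from our point until it meets $\phi_2$. Along it $\zeta>0$, $d\zeta/d\xi\approx\mu$, and $|d\mu/d\xi|\lesssim1$ by Lemma 5.1. Take a small constant $c_1$. On a first stretch of $\xi$-length $c_1\mu_0$ we have $\mu\ge\mu_0/2$. This stretch ends before $\phi_2$, because $\xi_2^->y_0$. On it,
\[
\int\Gamma_2\,d\xi\lesssim\mu_0^{-1}\int(1+\zeta^{-1/2})\,d\zeta\lesssim\mu_0^{-1}.
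\]
After it, $\zeta\gtrsim\mu_0^2$. So both $\Gamma_2$ and the value of $\Gamma_1$ at the shock are $O(\mu_0^{-1})$. By (5.3), $\mu_0\Gamma_1\lesssim1$ at our point.
\end{proof}

\begin{lem}
On each time slice of $\mathcal P_i$,
\begin{equation}\tag{5.6}
\mu'(\xi)-\mu'(\tilde\xi)=\int_{\tilde\xi}^\xi\tau f'''(y)\,dy+o(1)\Big(|\xi-\tilde\xi|+\max_{[\tilde\xi,\xi]}\mu\Big).
\end{equation}
\end{lem}

\begin{proof}
With the function $H$ of (5.1), put $X_1=X'-x^2\mu b_1H$. By (5.2) this removes $L\gamma_1$ from the equation for $X'$:
\[
LX_1=\e x\,\mathsf EX_1+x^2(H+HX_1)+W\,L\gamma_2,
\]
where $W$ has the form $x^2\mu H$. Put $X_2=X_1'-W\gamma_2'$. In $LX_2$ the last term contributes $W'L\gamma_2-(LW)\gamma_2'$. By (5.2) the terms in $(L\gamma_2)^2$ cancel, and
\[
W'L\gamma_2-(LW)\gamma_2'=\mu(b_1-b_2)W_{\gamma_1}L\gamma_1L\gamma_2+x^2O(1+\Gamma).
\]
Lemma 5.2 now gives
\[
LX_2=\e x\,\mathsf EX_2+x^2O(1+|X_2|+\Gamma).
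\]
By (3.1) and Lemma 5.1, $X_2=(\tau f''',f''')^T+o(1)$. So the first component $\mu_1$ of $X_1$ satisfies
\[
\mu_1=\mu'+o(1)\mu,\qquad\mu_1'=\tau f'''+o(1)(1+\mu^2\Gamma_2).
\]
Integrate in $\xi$, and use $\int\mu^2\Gamma_2\,d\xi\le\max\mu\int\Gamma_2\,dr\lesssim\max\mu$.
\end{proof}

\section{Birth and motion of the shocks}

\begin{lem}
Let $T_*$ be the final time of $\mathcal P_i$ and $\tau^*=\tau(T_*)$. Then $\tau^*\le\tau_i+o(1)$. As $t\uparrow T_*$, $V$ and $g$ converge uniformly in $\xi$, and $X$ converges in $C^1$. If $\mu(T_*,\cdot)$ has a zero $\xi^*$, then $(\tau^*,\xi^*)=(\tau_i,y_i)+o(1)$ and
\begin{equation}\tag{6.1}
\mu'(T_*,\xi)=\int_{\xi^*}^\xi\tau^*f'''(y)\,dy+o(1)|\xi-\xi^*|.
\end{equation}
In particular $\mu(T_*,\xi)\approx(\xi-\xi^*)^2$ for $|\xi-y_i|\le d$.
\end{lem}

\begin{proof}
By (A0) the other shock absorbs no label of $\mathcal P_i$. So $\mu>0$ there, and (4.7) gives the claims on $\tau^*$ and $\xi^*$. The convergence follows from (5.5) and $\int_t^{T_*}\Gamma\lesssim(T_*-t)^{1/3}$. A zero of $\mu(T_*,\cdot)$ is an interior minimum, so $\mu'$ vanishes there. As $\mu$ is Lipschitz, (5.6) gives (6.1).
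\end{proof}

On a shock let $J=[v]=krj/\e$. Since $\mu^\pm\dot\xi^\pm=\sigma-\lambda^\pm$, (2.12) gives, for labels in the pulse,
\begin{equation}\tag{6.2}
\frac{d\xi^\pm}{d\tau}=\pm\big(1+O(t^{-1/2})\big)\frac J{2\mu^\pm}.
\end{equation}

\begin{lem}
Let $\tau_i^*=\tau(T_i)$. On $\phi_i$, for $\tau\le\bar\tau$,
\begin{equation}\tag{6.3}
J^2\approx\mu^\pm\approx\delta_i^2+\tau-\tau_i^*,\qquad|(\mu')^\pm|\lesssim J,\qquad\xi_i^\pm=y_i^\pm(\max(\tau,\tau_i))+o(1).
\end{equation}
For $\tau\le\bar\tau$ we have $\mu\gtrsim1$ in the pulse outside $\mathcal B_1\cup\mathcal B_2$. If the $i$-th birth has occurred, then $\mu\gtrsim|\tau-\tau_i^*|+(\xi-\xi_i^*)^2$ in $\mathcal B_i$.
\end{lem}

\begin{proof}
{\bf Step 1: $\tau\le\tau_i+d^3$.} Put
\[
a_*=\tfrac12\tau_if'''(y_i),\qquad b_*=-f'(y_i),\qquad\varsigma=\tau-\tau_i^*,\qquad x_\pm=|\xi_i^\pm-\xi_i^*|.
\]
Write $\simeq$ for equality up to a factor in $[0.99,1.01]$. We take $d$ small and then $\eta$ small. The first equation of (4.6) is linear in $\mu$. With (4.7) and (6.1) it gives, in $\mathcal B_i$,
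\begin{equation}\tag{6.4}
\mu=\tilde a(\xi-\xi_i^*)^2-\tilde b\varsigma,\qquad\tilde a\simeq a_*,\quad\tilde b\simeq b_*.
\end{equation}
Initially $x_\pm\approx\delta_i$, with uniform constants by Lemma 6.1. As long as $a_*x_\pm^2\ge2b_*\varsigma$, the formula for $v'$ at time $T_i$ and (4.8) give $J\simeq b_*(x_++x_-)$.

Let $x_0=\min x_\pm$. At a first time with $a_*x_0^2=2b_*\varsigma$, (6.2) and (6.4) would give $dx_0/d\tau\ge0.9\,x_0/\varsigma$. This exceeds the slope $x_0/(2\varsigma)$ of the barrier, so there is no such time. Consequently $\mu\approx(\xi-\xi_i^*)^2$ on all remaining labels. By (6.2), $\min x_\pm^2$ has derivative $\gtrsim1$ and $\max x_\pm^2$ has derivative $\lesssim1$. Thus $x_\pm^2\approx\delta_i^2+\varsigma$. In particular $x_\pm\lesssim d^{3/2}$, so the shock stays in $\mathcal B_i$.

By (6.1), (5.5) and Lemma 5.1, $|(\mu')^\pm|\lesssim x_\pm+\varsigma+x_\pm^2\lesssim J$. The lower bound for $\mu$ in $\mathcal B_i$ follows from (6.4) and the barrier.

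{\bf Step 2: comparison with Burgers' equation.} Take any sequence of approximate solutions with $\eta\to0$. By Step 1 the functions $\xi_i^\pm$ are equicontinuous for $\tau\le\tau_i+d^3$. By (4.7) and (6.2), each limit solves (2.1) and satisfies $|\xi^\pm-y_i|^2\approx\tau-\tau_i$. By Lemma 2.1 it is $y_i^\pm$. On $[\tau_i+d^3,\bar\tau]$, the numerators and denominators in (2.1) are bounded below along $y_i^\pm$, and (6.2) is an $o(1)$ perturbation of (2.1). Gronwall's inequality completes the proof of (6.3).

By (6.3) and Lemma 6.1, all remaining pairs $(\tau,\xi)$ lie within $o(1)$ of the set $\{\xi\notin\mathcal O_\tau\}$. So [H3] and (4.7) give $\mu\gtrsim1$ outside $\mathcal B_1\cup\mathcal B_2$.
\end{proof}

Since $n=-2\e q/(k\mu r)$, (6.3) and Lemma 5.1 give
\[
j^2|n|\lesssim\e^3t^{-3},\qquad j^5|n_r|\lesssim\e^6t^{-6},\qquad j^2\gtrsim\e^3t^{-3}\big(\delta_i^2+\min(1,t-T_i)\big).
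\]
Thus (A0) and (A4) are improved for $\tau\le\bar\tau$.

For $\tau\ge\bar\tau$, the region behind $\phi_1$ lies in the tail, and $V=0$ ahead of $\phi_2$. Let $v_1=-v^+$ on $\phi_1$ and $v_2=v^-$ on $\phi_2$.

\begin{lem}
For $\tau\ge\bar\tau$ we have $J\approx v_i\approx\tau^{-1/2}$ on $\phi_i$, and
\begin{equation}\tag{6.5}
\Big|\frac d{d\tau}(\tau^{1/2}v_i)\Big|\lesssim\tau^{-5/4},\qquad\frac{d(\phi_i-t)}{d\tau}=(-1)^i\frac{v_i}2+o(1)\tau^{-3/4}.
\end{equation}
Between the shocks, $\mu\approx\tau$ and $\partial_rv=\tau^{-1}+O(\tau^{-2})$. Moreover $t-\phi_1\approx\phi_2-t\approx\tau^{1/2}$.
\end{lem}

\begin{proof}
By the choice of $\bar\tau$ and (4.7), $v_i(\bar\tau)\approx1$, and $q\approx1$, $\mu\approx\tau$ between the shocks. By (4.8), $\mu-\tau q$ is bounded. Hence $q/\mu=\tau^{-1}+O(\tau^{-2})$, and (4.6) gives the formula for $\partial_rv$.

On the outer side of $\phi_2$ we have $v=0$. On the rear side of $\phi_1$, (4.1) and (A2) give $|v|\lesssim\e^{1/2}s^{-3/2}\lesssim\e^{5/16}\tau^{-3/4}$. So $J=v_i+o(1)\tau^{-3/4}$. By (6.2), (4.6) and (4.8),
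\[
\frac{dv_i}{d\tau}=-\frac q{2\mu}J+O(t^{-1/2})=-\Big(\frac1{2\tau}+O(\tau^{-2})\Big)v_i+o(1)\tau^{-7/4}.
\]
Integration gives $v_i\approx\tau^{-1/2}$ and the first part of (6.5). Next, $\lambda-1=kp+O(|z|+|S|+p^2)$. So (2.11) and (4.4) give
\[
\frac t\e(\sigma-1)=\frac{v^-+v^+}2+O(t^{-1/2}),
\]
which is the second part. At $\tau=\bar\tau$ we have $t-\phi_1\ge1$ and $\phi_2-t\ge R$. The last claim follows by integration.
\end{proof}

In particular the shocks stay apart, $j^2|n|\lesssim\e^3t^{-3}$, and $\tau\lesssim s^2$ in the tail. With Lemma 4.4, this completes the improvement of (A0)--(A4).

\section{Second Order Estimate up to the origin}

It remains to improve (A5). Let $\Omega$ be the union of $\{\xi\le-R_1,\ \tau\le\bar\tau\}$ and $\{\tau\ge\bar\tau\}$, and let $\Omega_t$ be its time slice. By (4.1) and Lemmas 4.1 and 6.3, $r\hw\lesssim1$ in $\Omega$.

\begin{lem}
We have $\|Y\|_{L^{3/2}(\Omega_t)}+\|Y_0\|_{L^{3/2}(\Omega_t)}\le C\exp(Ct)$. Moreover $\hw$ is bounded near $r=0$ as $t\uparrow T$, with a bound which may depend on the approximate solution.
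\end{lem}

\begin{proof}
{\bf Step 1: the equations.} In $\Omega$, (2.6) and the definitions of $A,B,e$ give
\[
|\partial A|+|\partial B|+r(|\partial g_1|+|\partial n|+|\partial e|)\lesssim|Y|+\hw.
\]
Apply $L$ to the first equation of (2.5) and $M$ to the second. The commutator is $O(\hw)\partial_r$, and $\partial g_2$ occurs with a coefficient $O(rw+|p|)$. By (2.8) and Lemma 4.1,
\begin{equation}\tag{7.1}
|MY_1|+|LY_2|\lesssim\hw(|Y|+\hw)+\mathbf 1_{r\ge2R}|Y_0|+(1+r)^{-2}.
\end{equation}
For $r\ge2R$ we also have $|DY_0|\lesssim|Y_0|$. At $r=0$, $MA=LB=0$ and $A+B=0$, so $Y_1+Y_2=0$. At a shock with $\tau\ge\bar\tau$, (2.15) multiplied by $r$ gives
\begin{equation}\tag{7.2}
|Y_1^-|+|Y_0^-|\lesssim|Y_1^+|+|Y_0^+|+j^4(|Y_2^-|+|Y_2^+|)+1.
\end{equation}

{\bf Step 2: the integral estimate.} On a unit time interval take $\varpi$ from Lemma 4.2 and put $\psi(r)=\int_0^{\min(r,1)}\varpi=O(\e)$. Let $\Lambda$ be a large constant. Let $\Lambda_*$ equal $\Lambda$ between the shocks and $1$ elsewhere. Define
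\[
\mathcal E(t)=\int_{\Omega_t}\Big(\Lambda_*\exp(\Lambda\psi)|Y_1|^{3/2}+\exp(-\Lambda\psi)|Y_2|^{3/2}+\Lambda_*\mathbf 1_{r\ge2R}|Y_0|^{3/2}\Big)dr.
\]
We list the contributions to $d\mathcal E/dt$.

On $r\le1$ the exponential weights contribute at most $-C^{-1}\Lambda\int_0^1\varpi|Y|^{3/2}$. By (7.1), Young's inequality and (4.3), the other terms there are at most $C+C\int_0^1(1+\varpi)|Y|^{3/2}$. For large $\Lambda$ the sum is at most $C(1+\mathcal E)$. On $r\ge1$ we have $\hw\lesssim1/r$, and the interior terms are again at most $C(1+\mathcal E)$.

At $r=0$ the fluxes of $Y_1$ and $Y_2$ cancel. On $\xi=-R_1$ there is no flux of $Y_2$. The flux of $Y_1,Y_0$ there is $O(1+\Gamma^{3/2})$, whose integral over the time interval is bounded by Lemma 5.1.

At a shock, outgoing characteristics enter from both sides. By (2.12) they contribute at most $-C^{-1}j\sum_\pm|Y_2^\pm|^{3/2}$. This absorbs the terms $j^6|Y_2^\pm|^{3/2}$ which come from (7.2). At $\phi_2$, $Y_1^+=Y_0^+=0$. At $\phi_1$, the terms with $Y_1^+,Y_0^+$ in (7.2) are absorbed by the flux of these quantities into the shock, which carries the weight $\Lambda$.

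Hence $1+\mathcal E$ grows at most by a fixed factor in unit time. It is bounded at $t_0$. At $\tau=\bar\tau$ the pulse is added to $\Omega_t$. Its contribution is bounded, by Lemma 5.1 and $\mu\gtrsim1$. This proves the first claim.

{\bf Step 3: the pointwise bound.} For small $\varrho$ consider the region $T-\varrho\le t<T$, $r\le\varrho+2(T-t)$. Backward characteristics, reflected at $r=0$, stay in it. Let $Z(t)$ be the supremum of $|Y|$ over its part up to time $t$. By (4.2), $\hw\lesssim1+Z$. Integrating (7.1) along a reflected characteristic and using (4.3), we get
\[
Z(t)\le Z(T-\varrho)+C(\e+\varrho)(1+Z(t)).
\]
So $Z$ and $\hw$ are bounded.
\end{proof}

Since $t\ge t_0$ is large, Lemma 7.1 improves (A5).

\section{Global existence}

{\bf Proof of Theorem 1.1.} We first show that for each $\vartheta$ the approximate solution is global. Suppose that $[0,T)$ is a maximal interval on which it exists and satisfies (A0)--(A5), and that $T<\infty$.

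{\bf Case 1:} $\hw$ is bounded as $t\uparrow T$. The shocks are separated and their strengths are bounded below. The local theory continues the solution past $T$. The assumptions persist, because all of them have been improved.

{\bf Case 2:} $\hw$ is unbounded. By (4.1) and Lemmas 6.3 and 7.1, we have $\tau(T)\le\bar\tau$, and $\mu$ tends to zero somewhere in the pulse. By Lemma 6.2 this can happen only in a box $\mathcal B_i$ whose birth has not yet occurred. By Lemma 6.1, $\mu(T,\cdot)$ has exactly one zero there, and this zero is quadratic. Away from such zeros the gradient is bounded, so the solution is piecewise smooth up to time $T$. Thus we have a birth point, or one in each box, and we perform the construction of section 3. By (6.1) the new data satisfy (6.3), hence (A4) strictly. So the solution and the assumptions again continue past $T$.

Both cases contradict maximality. Hence $T=\infty$, and all the estimates above hold uniformly in $\vartheta$.

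Next we check the bounds in (ii) and (iii) for the approximate solutions. For $t\le t_0$, (ii) follows from the linear approximation. For $t\ge t_0$, we have $\int(|V|+r\hw)\,dr\lesssim\e$ over the tail, by (4.1) and Lemma 4.1. The same holds over the pulse, since $r|n|\,dr=2\e|q|\,d\xi/k$ and $|V|+r\hg\lesssim\e/t$ there. The jumps of $rV$ are $O(\e)$. This bounds the total variation. The decay of $U$ follows from (4.1), $\tau\lesssim s^2$, (4.4) and Lemma 6.3.

By (6.5) there are constants $\tilde\ell_i\approx1$ with
\[
v_i=\tilde\ell_i\tau^{-1/2}+O(\tau^{-3/4}),\qquad\phi_i-t=(-1)^i\tilde\ell_i\tau^{1/2}+O(\tau^{1/4}).
\]
Integrating $\partial_rv$ from $\phi_2$ gives $v=(r-t)/\tau+O(\tau^{-3/4})$ between the shocks. There $u-p=O(\e\tau t^{-2})$ by (4.4). Behind $\phi_1$, $|U|\lesssim\e t^{-1}\tau^{-3/4}$ by (4.1). This is (iii), with $\ell_i=\sqrt\e\,\tilde\ell_i$.

Finally, fix $\e$ and let $\vartheta\to0$. The approximate solutions are bounded, and they are uniformly BV in $(t,r)$ on compact subsets of $\{r>0\}$. Along a subsequence they converge almost everywhere, the birth points and the numbers $\ell_i$ converge, and the shock curves converge locally uniformly. They satisfy (1.1) and the entropy inequality up to the errors caused by $\omega$ and by the two modifications at the birth times. These errors tend to zero in distributions. So the limit is an entropy solution in $\mathbb R^3$, and it satisfies (ii) and (iii).

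Before the first birth, every approximate solution equals the classical solution. Lemma 6.1 gives $\e\log T_i=\tau_i+o(1)$. By Lemmas 6.2 and 6.3 and (4.1), the approximate solutions are uniformly Lipschitz on each side of the shocks, locally away from the birth points and the origin. So the traces converge and satisfy (2.11) with $\omega=0$. By (6.3) and Lemma 6.3 we have $j>0$ for $t>T_i$, with $j^2$ comparable to $t-T_i$ near $T_i$.

Off the shocks and the origin, Lemmas 5.1 and 7.1 bound $V_{rr}$ locally in $L^\infty_tL^{3/2}_r$. By interpolation and (2.2), the limit is $C^1$ there. Near the origin, Lemma 4.2 gives $|\partial V|\le C(t)r^{-2/3}$ uniformly in $\vartheta$, so the limit is continuous up to $r=0$. This proves (i). \hfill$\Box$

\end{document}
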